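\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand\Bk{\mathbf k}
\newcommand\Bc{\mathbf c}
\newcommand\Bm{\mathbf m}
\newcommand\ZZ{\mathbb Z}
\newcommand\NN{\mathbb N}
\newcommand\CS{\mathcal S}
\newcommand\CC{\mathcal C}
\newcommand\CG{\mathcal G}
\newcommand\CH{\mathcal H}
\newcommand\SA{\mathscr A}
\newcommand\SD{\mathscr D}
\newcommand\SP{\mathscr P}
\newcommand\wt{\widetilde}
\newcommand\ol{\overline}
\newcommand\Ann{\operatorname{Ann}}
\newcommand\GapP{\mathsf{GapP}}
\newcommand\PP{\mathsf{PP}}
\newcommand\PS{\mathsf{PSPACE}}
\newcommand\para[1]{\par\medskip\textbf{#1}\ }
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1}\ \itshape}{\par\medskip}

\begin{document}

\begin{center}
{\bf Complexity of computing $p$-canonical bases, \\
and KLR algebras of non-symmetric type}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

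\begin{quote}\small
{\sc Abstract.}
The canonical basis of a quantum group of finite type is computed by a triangular algorithm. The KLR algebra over a field gives a second basis, which encodes the characters of simple modules. We prove that computing this second basis is $\PS$-complete in type $A$ in every positive characteristic, and in type $C$ in characteristic zero. Hence, unless $\PP=\PS$, it is given by no algorithm of Kazhdan--Lusztig type and by no combinatorial rule, even with signs. This last conclusion also holds for the decomposition numbers of symmetric groups. The proof realizes the apolar algebra of an arbitrary multilinear form as a weight space of a simple module.
\end{quote}

\bigskip
\begin{center}{\sc Introduction}\end{center}

Fix a Cartan datum of finite type, and let $\mathbf U_q^-$ be the corresponding algebra with generators $f_i$. Lusztig's canonical basis $\mathbf B$ of $\mathbf U_q^-$ can be computed by a triangular algorithm \cite{L}. In the form given by Antor \cite{A} for symmetric types, and by Shoji and Zhou \cite{SZ1} for non-symmetric types, one expands a monomial basis in a PBW basis and factors the resulting matrix as $H=PQ$. Then $P$ expresses $\mathbf B$ by the PBW basis, and $Q$ expresses the monomials by $\mathbf B$. An affine version is given in \cite{SZ2}.

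The indecomposable projective modules of the KLR algebra over a field $\Bk$ give another basis $\mathbf B^{\Bk}$ (\cite{KL1}, \cite{KL2}, \cite{R1}). In the expansion of a monomial $\Bm$, the coefficient attached to a simple module $L$ is the graded dimension of a weight space $L_{\Bm}$. Thus to know $\mathbf B^{\Bk}$ is to know the simple characters. If the Cartan datum is symmetric and $\Bk$ has characteristic zero, then $\mathbf B^{\Bk}=\mathbf B$ by \cite{VV}, \cite{R2}, and the algorithm applies.

Neither hypothesis can be dropped. In characteristic $p$ one obtains the $p$-canonical basis, which differs from $\mathbf B$ already in type $A$, by Williamson \cite{W1}. In non-symmetric types the two bases differ even in characteristic zero, as Tsuchioka observed (see \cite{BD}). These two cases are tied to the modular representations of symmetric groups \cite{BK}, and to the category $\mathcal O$ of the queer Lie superalgebra \cite{BD}. It is a basic problem to find for them an algorithm of a similar nature, or any combinatorial formula.

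In this paper we determine the complexity of this problem. A formula which counts combinatorial objects with signs defines a function in the class $\GapP$. So does every algorithm of Kazhdan--Lusztig type, in the wide sense of 1.2. Our results are as follows.

\begin{enumerate}
\item[(1)] Computing $\dim L_{\Bm}$ is $\PS$-complete in type $A$ in each fixed characteristic $p>0$, and in type $C$ in characteristic zero (Theorem 2.7).
\item[(2)] In both cases, unless $\PP=\PS$, neither $\dim L_{\Bm}$ nor the analogue of the matrix $P$ belongs to $\GapP$ (Theorem 2.7).
\item[(3)] Computing the formal characters of the simple modules $D^\mu$ of symmetric groups is $\PS$-hard. Unless $\PP=\PS$, the decomposition numbers $[S^\lambda:D^\mu]$ do not belong to $\GapP$ (Theorem 7.2).
\end{enumerate}

The hardness statements are unconditional. The equality $\PP=\PS$ would collapse the counting hierarchy to its first level. In (3) the prime $p$ is a part of the input. We do not treat symmetric groups for a fixed $p$, nor type $B$ in characteristic zero.

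These results come from a universality theorem (Theorem 2.6). For every multilinear form $F$ with integer coefficients, we construct a simple module $L$ and a monomial $\Bm$ such that $L_{\Bm}$ is the apolar algebra of $F$. The construction has two steps. First we attach to any acyclic quiver an Euler class $\epsilon$ on a product of Grassmannians, and we realize the image of multiplication by $\epsilon$ as a weight space in type $A$. After folding to type $C$, the arrows may also carry signs. Next we use either these signs or reduction modulo $p$ to cancel the middle term of a binary quadratic form, and we build any $F$ from this cancellation.

The closest earlier work is Williamson's \cite{W1}, \cite{W2}. Multiplicities of parity sheaves are ranks of intersection forms \cite{JMW}, and \cite{W2} realizes certain Euler numbers as $1\times1$ intersection forms. The idea of using a smooth fibre with an explicit Euler class comes from there. We need forms of exponential size, with control of their rank. The Euler class of a quiver appears in Crawley-Boevey \cite{CB}. The deformed modules of Section 3 are of the kind used in \cite{EM} and \cite{We}. For ordinary characters of symmetric groups, Ikenmeyer, Pak and Panova \cite{IPP} used complexity theory to exclude an unsigned rule for the absolute value. Those characters do have a signed rule, whereas (3) excludes signed rules as well.

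\bigskip
\begin{center}{\sc Contents}\end{center}

1. Algorithms of Kazhdan--Lusztig type

2. Simple modules of KLR algebras

3. A formula for weight spaces

4. Monomials attached to configurations

5. Euler classes of signed quivers

6. Complexity of simple characters

7. Symmetric groups

8. Examples

\section{Algorithms of Kazhdan--Lusztig type}

\para{1.1.}
All integers in an input are written in unary. A function belongs to $\#\mathsf P$ if it counts the strings of polynomial length which pass a polynomial time test. The class $\GapP$ consists of the differences of two such functions. By \cite{FFK},

\medskip\noindent
(1.1.1) \ $\GapP$ is closed under sums indexed by strings of polynomial length, and under products of polynomially many factors.

\medskip
A language belongs to $\PP$ if it has the form $\{x\mid g(x)>0\}$ with $g\in\GapP$. We have $\mathsf{NP}\subset\PP\subset\PS$. A function is $\PS$-hard if every language in $\PS$ can be decided in polynomial time with this function as an oracle. It is $\PS$-complete if, in addition, it is computable in polynomial space.

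\para{1.2.}
A \emph{triangular family} assigns to each input a finite set $X$, a function $\mathrm h:X\to\ZZ$, and a matrix $H=(h_{c'c})_{c',c\in X}$ over $\ZZ[q,q^{-1}]$, subject to the following conditions.
\begin{enumerate}
\item[(i)] $X$ is a set of strings of polynomial length, recognized in polynomial time. The values of $\mathrm h$ and the exponents of $q$ in $H$ are polynomially bounded.
\item[(ii)] The $(c',c)$-entry of $H-1$ vanishes unless $\mathrm h(c')>\mathrm h(c)$.
\item[(iii)] The coefficient of $q^k$ in $h_{c'c}$ is a $\GapP$ function of the input and of $(c',c,k)$.
\end{enumerate}
An \emph{algorithm of Kazhdan--Lusztig type} produces from $H$ a unitriangular matrix $P$ with off-diagonal entries in $q\ZZ[q]$, in one of two ways. Either $H=PQ$ with $Q$ bar-invariant, as in \cite{A} and \cite{SZ1}, or $H\ol H=1$ and $P=H\ol P$, as for Kazhdan--Lusztig polynomials.

The next observation is in the spirit of Brenti's formula \cite{Br}.

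\begin{stmt}{Proposition 1.3.}
For a triangular family, the coefficients of $H^{-1}$, $P$ and $Q$ belong to $\GapP$.
\end{stmt}

\begin{proof}
A chain along which $\mathrm h$ strictly increases has polynomial length. Hence (1.1.1) applies to $H^{-1}=\sum_k(1-H)^k$.

Let $\pi$ be the $\ZZ$-linear map with $\pi(1)=0$ and $\pi(q^{\pm k})=\pm q^k$ for $k>0$. If $H=PQ$ and $c'\neq c$, then
\[
p_{c'c}=\pi(a),\qquad q_{c'c}=a-\pi(a),\qquad
a=h_{c'c}-\sum_{d\ne c,c'}p_{c'd}\,q_{dc}.
\]
We unfold this recursion. A coefficient becomes a sum over chains from $c$ to $c'$, bracketings of the chain, and choices of exponents at the brackets. Each term is an explicit integer times a product of polynomially many coefficients of $H$. So (1.1.1) applies again. If $P=H\ol P$, then $p_{c'c}$ is the part of positive degree of $\sum_{d\neq c'}h_{c'd}\,\ol{p_{dc}}$, and we argue in the same way.
\end{proof}

\section{Simple modules of KLR algebras}

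\para{2.1.}
We consider two oriented Dynkin diagrams, the second being a folding of the first.

In type $A$, let $I=\{0,\pm1,\dots,\pm n\}$, with arrows $i\to j$ between consecutive integers, pointing away from $0$. Set $Q_{ij}(u,v)=u-v$ for $i\to j$.

In type $C$, let $I=\{0,1,\dots,n\}$, with arrows $i\to i+1$ and with $\alpha_0$ long. Set $Q_{01}(u,v)=u-v^2$, and $Q_{i,i+1}(u,v)=u-v$ for $i\geq 1$.

In both types $Q_{ji}(v,u)=Q_{ij}(u,v)$, and $Q_{ij}=1$ for distinct vertices which are not joined. For $-n\le l\le n$, we write $[l]=l$ in type $A$, and $[l]=|l|$ in type $C$. The positive roots which involve $\alpha_0$ are
\[
\beta(i,j)=\sum_{-j\le l\le i}\alpha_{[l]}\qquad(0\le i,j\le n).
\]
The field $\Bk$ is arbitrary in type $A$, and has characteristic $\ne2$ in type $C$.

\para{2.2.}
Let $\gamma$ be a sum of $r=|\gamma|$ simple roots. The KLR algebra $R=R(\gamma)$ is generated by $x_k$, $\tau_k$, and idempotents $e(\nu)$ for the words $\nu\in I^r$ of weight $\gamma$. It has an anti-involution $\psi$ fixing these generators. Set
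\[
\omega_{ij}(u,v)=
\begin{cases}
Q_{ij}(u,v)&\text{ if } i\to j,\\
(u-v)^{-1}&\text{ if } i=j,\\
1&\text{ otherwise.}
\end{cases}
\]
Then $R$ acts faithfully on $\SP=\bigoplus_\nu\Bk[x_1,\dots,x_r]$ (\cite{KL2}, \cite{R1}). Here $e(\nu)$ is a projection, $x_k$ acts by multiplication, and
\begin{equation*}\tag{2.2.1}
(\tau_kf)_\nu=\omega_{\nu_k\nu_{k+1}}(x_k,x_{k+1})
\bigl(s_kf_{s_k\nu}-\delta_{\nu_k,\nu_{k+1}}f_\nu\bigr).
\end{equation*}
Modules are graded, and simple modules are considered up to shift. We call $\nu$ a word of $M$ if $e(\nu)M\neq0$.

A monomial $\Bm=f_{i_1}^{(a_1)}\cdots f_{i_l}^{(a_l)}$ determines the word $\nu(\Bm)=i_1^{a_1}\cdots i_l^{a_l}$, divided into $l$ blocks. Let $w$ be the longest element of $\mathfrak S_{a_1}\times\dots\times\mathfrak S_{a_l}$, and set
\[
\tau_{\Bm}=\tau_we(\nu(\Bm)),\qquad M_{\Bm}=\tau_{\Bm}M .
\]
By the structure of nil Hecke algebras, $M_{\Bm}$ consists of the vectors in $e(\nu(\Bm))M$ killed by all the $\tau_k$ inside the blocks, and
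\begin{equation*}\tag{2.2.2}
\dim e(\nu(\Bm))M=a_1!\cdots a_l!\,\dim M_{\Bm}.
\end{equation*}
In particular, $\SP_{\Bm}$ consists of the polynomials which are symmetric in each block.

\para{2.3.}
We order the positive roots $\beta_1<\dots<\beta_N$ by comparing the vectors $\beta/|\beta|$ lexicographically, beginning with the coefficient of $\alpha_0$. This order is convex. The roots not involving $\alpha_0$ come first, and the $\beta(i,j)$ follow by weakly decreasing height.

We recall the classification of simple modules (\cite{M}, \cite{BKM}). For each $\beta$ there is a cuspidal simple module $S_\beta$. Each prefix of a word of $S_\beta$ has as its weight a sum of roots $\ge\beta$, and each suffix a sum of roots $\le\beta$. For $\Bc\in\NN^N$, the module
\[
\ol\Delta(\Bc)=S_{\beta_1}^{\circ c_1}\circ\dots\circ S_{\beta_N}^{\circ c_N}
\]
has a simple head $L(\Bc)$. Every simple module arises in this way exactly once.

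Set $\gamma_k(\Bc)=\sum_{l\le k}c_l\beta_l$. Let $\Theta_k$ be the non-empty open cone of linear forms which are positive on $\beta_1,\dots,\beta_k$ and negative on the other positive roots. For $\theta\in\Theta_k$, the value of $\theta$ on a prefix of a word of $S_\beta$ is at most $\max(0,\theta(\beta))$. Therefore,

\medskip\noindent
(2.3.1) \ for both $\ol\Delta(\Bc)$ and $L(\Bc)$, the maximum of $\theta\in\Theta_k$ on the weights of prefixes of words is $\theta(\gamma_k(\Bc))$.

\medskip
These maxima determine $\Bc$. Let $w_k$ be the Weyl group element such that $\beta_1,\dots,\beta_k$ are the positive roots made negative by $w_k^{-1}$. Put $\theta_k(\beta)=-\operatorname{ht}(w_k^{-1}\beta)$, and $\mathrm h(\Bc)=\sum_k\theta_k(\gamma_k(\Bc))$. This is a polynomially bounded integer. Since $\theta_k$ lies in the open cone $\Theta_k$, (2.3.1) gives

\medskip\noindent
(2.3.2) \ if $L(\Bc)$ occurs in $\ol\Delta(\Bc')$ and $\Bc\ne\Bc'$, then $\mathrm h(\Bc)<\mathrm h(\Bc')$.

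\medskip
The matrix $P^{\Bk}=([\ol\Delta(\Bc'):L(\Bc)])$ is unitriangular. It expresses $\mathbf B^{\Bk}$ by the PBW basis at $q=1$.

\para{2.4.}
The simple modules form the crystal $B(\infty)$, where $\tilde f_iL$ is the head of $L\circ S_{\alpha_i}$ \cite{LV}. By \cite{TW}, their labels for the various convex orders are Lusztig's labels. Thus $\tilde e_i$ lowers the last coordinate if the order ends with $\alpha_i$, and a braid move changes the label by an explicit piecewise linear formula.

Our order is the order by $\phi(\beta)/|\beta|$ for a suitable linear form $\phi$. By moving $\phi$ along a generic segment, we reach an order ending with $\alpha_i$, using at most one braid move for each subsystem of rank two. Hence,

\medskip\noindent
(2.4.1) \ the crystal operators on the labels $\Bc$, and an expression $L(\Bc)=\tilde f_{j_r}\cdots\tilde f_{j_1}\mathbf 1$, are computable in polynomial time.

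\para{Remark 2.5.}
The algorithm of \cite{SZ1} fits into 1.2, with the function $\mathrm h$ of 2.3 for the convex order used there. Indeed, the monomial labelled by $\Bc$ has prefixes of weights $\gamma_k(\Bc)$, which gives (ii). Root vectors are iterated $q$-commutators, and the inner product of two monomials is a sum over permutations \cite[Thm. 5.20]{SZ1}, which gives (iii). This remark is not used below.

\medskip
The main theorems concern the following two cases.
\begin{enumerate}
\item[(A)] Type $A$, and $\Bk=\mathbb F_p$.
\item[(C)] Type $C$, and $\Bk=\mathbb Q$.
\end{enumerate}
Simple modules of KLR algebras are absolutely simple, so only the characteristic matters.

For $J\subset[1,m]$, set $Y_J=\prod_{j\in J}Y_j$. Let $y_j$ act by $y_jY_J=Y_{J\setminus\{j\}}$ if $j\in J$, and by $0$ otherwise. The \emph{apolar algebra} of a linear combination $F$ of the $Y_J$ is $A_F=\Bk[y_1,\dots,y_m]/\Ann F$, with $\deg y_j=2$. As a vector space, it is isomorphic to the span of all the partial derivatives of $F$.

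\begin{stmt}{Theorem 2.6.}
Assume {\rm(A)} or {\rm(C)}. Let $F=\sum_{k=1}^K\pm Y_{J_k}$, where the $J_k\subset[1,m]$ have the same size $D\ge2$, and may be repeated. One can compute $n$, $\Bc$ and $\Bm$ such that
\[
L(\Bc)_{\Bm}\simeq A_F
\]
as graded vector spaces, up to shift. The time needed is polynomial in $m$ and $K$, and in $p$ in case {\rm(A)}. The rank $n$ does not depend on $p$, and $\Bc$ is supported on the roots $\beta(i,j)$.
\end{stmt}

\begin{stmt}{Theorem 2.7.}
Assume {\rm(A)} for a fixed $p$, or {\rm(C)}.
\begin{enumerate}
\item[(i)] The function $(n,\Bc,\Bm)\mapsto\dim L(\Bc)_{\Bm}$ is $\PS$-complete.
\item[(ii)] If this function, or the function $(n,\Bc',\Bc)\mapsto[\ol\Delta(\Bc'):L(\Bc)]$, belongs to $\GapP$, then $\PP=\PS$.
\end{enumerate}
In particular, unless $\PP=\PS$, neither function is obtained by setting $q=1$ in an algorithm of Kazhdan--Lusztig type.
\end{stmt}

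Theorem 2.6 is proved in Section 5, and Theorem 2.7 in Section 6.

\section{A formula for weight spaces}

\para{3.1.}
A \emph{segment} $s$ of shape $(i,j)$ consists of the boxes $(s,l)$ for $-j\le l\le i$. For $l\ne0$, let $l^\circ$ be the neighbour of $l$ nearer to $0$. We call $(s,l^\circ)$ the parent of $(s,l)$. The \emph{letter} of $(s,l)$ is $[l]$.

We attach a variable $z_s$ to $s$, and a \emph{value} to each box. In type $A$, all the values are $z_s$. In type $C$, the value of $(s,l)$ is $z_s$, $z_s^2$ or $-z_s$ according as $l>0$, $l=0$ or $l<0$. For distinct boxes $b,b'$ with letters $i,i'$ and values $u,u'$, set $\omega(b,b')=\omega_{ii'}(u,u')$. This is a well-defined rational function. It is zero exactly when $b$ is the parent of $b'$.

Fix a finite set $\CS$ of segments, in which segments of the same weight have the same shape. Let $G$ be the group of permutations of $\CS$ preserving shapes. Set $\Lambda=\Bk[z_s\mid s\in\CS]^G$, with augmentation ideal $\Lambda_+$.

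A \emph{shuffle} $T$ of type $\Bm=f_{i_1}^{(a_1)}\cdots f_{i_l}^{(a_l)}$ is an ordered partition of all the boxes into $l$ blocks with two properties. The $k$-th block has $a_k$ boxes, all with letter $i_k$. The parent of a box lies in an earlier block. We write $b>_Tb'$ if $b$ lies in a later block than $b'$, and $b\le_Tb'$ otherwise. A shuffle is \emph{thin} if its blocks are singletons. Set
\[
\mu(T)=\prod_{b>_Tb'}\omega(b,b'),\qquad
\Pi(T,T')=\prod_{b>_Tb',\ b\le_{T'}b'}\omega(b,b').
\]
These are non-zero, and
\begin{equation*}\tag{3.1.1}
\mu(T)/\mu(T')=\Pi(T,T')/\Pi(T',T).
\end{equation*}

\para{3.2.}
We evaluate $f\in\Lambda\otimes\SP$ at a thin shuffle $t=(t_1,\dots,t_r)$ by taking the component at the word of $t$, and substituting the value of $t_k$ for $x_k$. Let $\SA$ be the resulting space of functions on thin shuffles. These functions are $G$-equivariant, and $\SA$ is finite over $\Lambda$. By (2.2.1),
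\begin{equation*}\tag{3.2.1}
(\tau_kf)(t)=\omega(t_k,t_{k+1})\bigl(f(s_kt)-\delta f(t)\bigr),
\end{equation*}
where $\delta=1$ if $t_k$ and $t_{k+1}$ have the same letter, and $\delta=0$ otherwise. If $s_kt$ is not a shuffle, then $\omega(t_k,t_{k+1})=0$. Hence $\SA$ is a quotient $R$-module of $\Lambda\otimes\SP$.

Set $\langle f,g\rangle=\sum_t\mu(t)f(t)g(t)$. The product $\mu(t)\omega(t_k,t_{k+1})$ is unchanged when $t$ is replaced by $s_kt$. So we have $\langle xf,g\rangle=\langle f,\psi(x)g\rangle$ for $x\in R$.

An element $f\in\SA_{\Bm}$ takes one value $f(T)$ on all the thin refinements of a shuffle $T$ of type $\Bm$. The formula for the longest Demazure operator reads
\[
(\tau_{\Bm}g)(T)=\sum_{t\text{ refines }T}g(t)\mu(t)/\mu(T).
\]
Thus, for $f\in\SA_{\Bm}$ and $g\in\SA$,
\begin{equation*}\tag{3.2.2}
\langle f,g\rangle=\sum_{T\text{ of type }\Bm}\mu(T)\,f(T)\,(\tau_{\Bm}g)(T).
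\end{equation*}

\para{3.3.}
Let $c_k$ be the number of segments of weight $\beta_k$. We define a shuffle $T_0$, of a type $\Bm_0$, as follows. A block consists of the boxes with a given letter in the segments of a given weight. The blocks are ordered first by this weight, and then by the letter, in the order $0,1,-1,2,-2,\dots$. The following fact is clear from the order of the roots.

\medskip\noindent
(3.3.1) \ In a segment of weight $\beta$, a non-empty proper set of boxes which is closed under taking parents has as its weight a root $>\beta$. The weight of its complement is a sum of roots $<\beta$.

\medskip
The shuffle $T_0$ is the only one of type $\Bm_0$. In fact, let $\beta_k$ be the least weight of a segment. In any shuffle of type $\Bm_0$, the first group of blocks has weight $c_k\beta_k$. It meets each segment in the empty set, or in a set whose weight is a root $\ge\beta_k$. By the definition of the order, all these roots are equal to $\beta_k$. So the group is the union of the segments of weight $\beta_k$, and we continue by induction.

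Let $v_0\in\SA$ be equal to $1$ on the refinements of $T_0$, and to $0$ elsewhere. By $G$-equivariance, $\SA_{\Bm_0}=\Lambda v_0$. Set $(f,g)=\langle f,g\rangle/\mu(T_0)$ and $\SD=\Lambda Rv_0$. By (3.2.2) we have $\tau_{\Bm_0}g=(v_0,g)v_0$ for $g\in\SA$. Therefore
\begin{equation*}\tag{3.3.2}
(\SD,\SA)\subset\Lambda .
\end{equation*}

\begin{stmt}{Lemma 3.4.}
{\rm(i)} The module $L=\SD/\{f\in\SD\mid(f,\SD)\subset\Lambda_+\}$ is isomorphic to $L(\Bc)$.

{\rm(ii)} For every $\Bm$, the dimension of $\ol\Delta(\Bc)_{\Bm}$ is the number of shuffles of type $\Bm$.
\end{stmt}

\begin{proof}
(i) \ The module $L$ is finite-dimensional, since $\Lambda_+$ kills it. There is a polynomial $g$ in the $x_k$ with $\tau_{\Bm_0}gv_0=v_0$. So $(v_0,gv_0)=1$, and $v_0\ne0$ in $L$. If $f\ne0$ in $L$, then $(v_0,xf)\notin\Lambda_+$ for some $x\in R$. Thus $\tau_{\Bm_0}xf$ is a non-zero multiple of $v_0$ in $L$. Hence $L$ is simple.

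Each word of $L$ is the word of a thin shuffle. By (3.3.1), a form $\theta\in\Theta_k$ is at most $\theta(\gamma_k(\Bc))$ on its prefixes. This bound is attained for $\nu(\Bm_0)$. So $L\simeq L(\Bc)$ by (2.3.1).

(ii) \ By the shuffle formula for characters, we may assume that there is one segment, of weight $\beta$. Then $\SA_{\Bm}$ is free over $\Lambda=\Bk[z]$. By interpolation, its rank is the number of shuffles of type $\Bm$. By (3.3.1) and (2.3.1), the label of a composition factor of $\SA/z\SA$ contains no root $<\beta$. Hence every factor is $S_\beta$. There is only one factor, because there is only one shuffle of type $\Bm_0$.
\end{proof}

\para{3.7.}\hspace{-0.3em}\footnote{Paragraphs 3.5 and 3.6 do not occur.}
Let $\CS_a$ be the set of segments of shape $a$. Choose decompositions $\CS_a=\CS_a^+\sqcup\CS_a^-$, and let $G'\subset G$ be their stabilizer. Set
\[
\CH=\Bk[z_s\mid s\in\CS]^{G'},\qquad
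\ol\CH=\CH/\Lambda_+\CH,\qquad
\partial=\prod_a\ \prod_{s\in\CS_a^-,\ s'\in\CS_a^+}(z_s-z_{s'}).
\]
Then $\ol\CH$ is the cohomology ring of a product of Grassmannians. Put $\int f=\sum_{\sigma\in G/G'}\sigma(f/\partial)$. By equivariant Poincar\'e duality, $\CH$ is free over $\Lambda$, and $(f,g)\mapsto\int fg$ is a perfect pairing $\CH\times\CH\to\Lambda$.

\begin{stmt}{Proposition 3.8.}
Let $T$ be a shuffle of type $\Bm$, and put $\epsilon=\Pi(T_0,T)$. Assume the following.
\begin{enumerate}
\item[(a)] $G$ is transitive on the shuffles of type $\Bm$, and the stabilizer of $T$ is $G'$.
\item[(b)] The map $\SA_{\Bm}\to\CH$, $f\mapsto f(T)$, is surjective.
\item[(c)] $\Pi(T,T_0)=\pm\partial^{-1}$.
\end{enumerate}
Then $\epsilon\in\CH$, and $L(\Bc)_{\Bm}\simeq\ol\CH/\Ann\epsilon$ as graded vector spaces, up to shift.
\end{stmt}

\begin{proof}
By (a) and (b), we may identify $\SA_{\Bm}$ with $\CH$. Since $\SD_{\Bm}$ is stable under $\Lambda$ and under the polynomials symmetric in each block, it is an ideal of $\CH$. By (3.1.1), (3.2.2) and (c),
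\begin{equation*}\tag{3.8.1}
(f,g)=\pm\int f\cdot(\tau_{\Bm}g)/\epsilon
\qquad(f\in\SA_{\Bm},\ g\in\SA).
\end{equation*}
As the pairing is perfect, (3.3.2) implies that $\SD_{\Bm}\subset\epsilon\CH$.

We show that $\epsilon\in\SD_{\Bm}$. Choose a thin refinement $t$ of $T$ in which, inside each block, $b$ precedes $b'$ whenever $b>_{T_0}b'$. Let $s_{k_1},\dots,s_{k_l}$ be a shortest sequence of adjacent transpositions which turns $t$ into a refinement of $T_0$. It exchanges exactly the pairs $(b,b')$ with $b>_{T_0}b'$ and $b\le_Tb'$, and all the intermediate orders are shuffles. Put $f=\tau_{k_1}\cdots\tau_{k_l}v_0$. When we expand $f(t)$ by (3.2.1), no proper subsequence reaches a refinement of $T_0$. Hence $f(t)=\epsilon$.

The values of $f$ are homogeneous of degree $\deg\epsilon$. If $f\notin\SD_{\Bm}$, then by applying operators $\tau_k$ inside the blocks we obtain a non-zero element of $\SD_{\Bm}$ of smaller degree. This contradicts $\SD_{\Bm}\subset\epsilon\CH$. Thus $\SD_{\Bm}=\epsilon\CH$.

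By (3.8.1), the element $\epsilon h$ vanishes in $L$ if and only if $\int\epsilon h\CH\subset\Lambda_+$. This means that $\epsilon h=0$ in $\ol\CH$. The proposition follows from Lemma 3.4.
\end{proof}

\section{Monomials attached to configurations}

\para{4.1.}
A \emph{configuration} is a finite set $\wt\CC\subset\ZZ_{>0}^2$ with the following properties.

\medskip\noindent
(4.1.1) \ Distinct points have distinct first coordinates, and distinct second coordinates.

\noindent
(4.1.2) \ Let $a=(i,j)\in\wt\CC$. If $b=(i-1,j')\in\wt\CC$, then $j'<j-1$. If $b=(i',j-1)\in\wt\CC$, then $i'<i-1$.

\medskip
In either case of (4.1.2), we draw an arrow $a\to b$. In type $A$, set $\CC=\wt\CC$. In type $C$, we require that $\wt\CC=\CC\sqcup\ol\CC$, where $\ol{(i,j)}=(j,i)$.

Let $\CS=\bigsqcup_{a\in\CC}(\CS_a^+\sqcup\CS_a^-)$ be a set of segments as in 3.7. In type $A$, set $\wt\CS=\CS$. In type $C$, we give each segment $s$ a second name $\bar s$, with the transposed shape, and put
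\[
(\bar s,l)=(s,-l),\qquad z_{\bar s}=-z_s,\qquad
\CS^\pm_{\bar a}=\ol{\CS_a^\pm},\qquad \wt\CS=\CS\sqcup\ol\CS .
\]

\para{4.2.}
We order $\NN^2$ componentwise, and we call its elements cells. For $a=(i,j)\in\wt\CC$, let $j'$ and $i'$ be as in (4.1.2). If the point in question does not exist, we put $j'=j-1$, respectively $i'=i-1$. The \emph{hook} of $a$ is
\[
\Omega_a=\{(i,l)\mid j'<l\le j\}\cup\{(l,j)\mid i'<l\le i\}.
\]
A cell can lie in $\Omega_a$ only if it is below $a$ and shares a coordinate with $a$. Hence (4.1.1) and (4.1.2) imply the following.

\medskip\noindent
(4.2.1) \ A point of $\wt\CC$ lies in no hook but its own. The cells $(i,j')$, $(i-1,j-1)$ and $(i',j)$ lie in no hook. Every cell of $[0,a]\setminus\Omega_a$ is below one of these three.

\medskip
Define an order ideal $O_s$ of $\NN^2$ by $O_s=[0,a]$ for $s\in\CS_a^+$, and $O_s=[0,a]\setminus\Omega_a$ for $s\in\CS_a^-$. The \emph{stage} of a box is defined, for $l\ge0$, by
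\begin{align*}
\kappa(s,l)&=\max\{k\mid(\max(l,k),k)\in O_s\},\\
\kappa(s,-l)&=\max\{k\mid(k,\max(l,k))\in O_s\}.
\end{align*}
The stage of a box is at most that of its parent. Let $T$ be the shuffle whose blocks consist of the boxes with a given stage and a given letter. The blocks are ordered by decreasing stage, and then by the letter as in 3.3. Let $\Bm$ be the type of $T$.

\begin{stmt}{Lemma 4.3.}
The shuffle $T$ satisfies {\rm(a)} and {\rm(b)} of Proposition 3.8.
\end{stmt}

\begin{proof}
For a cell $c$, let $W_c$ be the set of $s\in\wt\CS$ of shape $\ge c$, and let $U_c=\{s\mid c\in O_s\}$.

Let $T'$ be any shuffle of type $\Bm$. We define $\kappa'$ by giving to each block of $T'$ the stage of the corresponding block of $T$. Let $U'(l;k)$ be the set of $s\in\wt\CS$ such that $(s,l)$ is a box and $\kappa'(s,l)\ge k$. Its cardinality depends only on $\Bm$, and $U'(l;k)\subset U'(l^\circ;k)$.

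For $T'=T$, the sets $U'(l;k)$ with $|l|\le k$ coincide. By counting, they coincide for every $T'$. So we may define $U'_{(i,j)}$ to be $U'(i;j)$ if $i\ge j$, and $U'(-j;i)$ if $i\le j$. For $T'=T$, this is $U_{(i,j)}$. In general, $U'_c$ decreases as $c$ increases, and
\[
U'_c\subset W_c,\qquad |U'_c|=|U_c|.
\]

If $c$ lies in no hook, then $U_c=W_c$, and so $U_c'=W_c$. Let $s$ have shape $a$. By (4.2.1), the order ideal $O'_s=\{c\mid s\in U_c'\}$ contains $[0,a]\setminus\Omega_a$. Since $a$ lies in no other hook, $W_a\setminus U'_a$ is a subset of $\CS_a$, of cardinality $|\CS_a^-|$. After applying an element of $G$, we may assume that it equals $\CS_a^-$ for every $a$. Then $O_s'\supset O_s$ for all $s$. By counting, $U'_c=U_c$ for all $c$, and hence $T'=T$. The stabilizer of $T$ is $G'$, because $\CS_a^-=W_a\setminus U_a$. This proves (a).

The set $U_a$ corresponds to a union of blocks of $T$ with one non-zero letter. So the image of the map in (b) contains the symmetric polynomials in the $z_s$, $s\in U_a$. Those in the $z_s$, $s\in W_a$, belong to $\Lambda$. By dividing the generating series of the elementary symmetric polynomials, we obtain those in the $z_s$, $s\in\CS_a^-$. These generate $\CH$ over $\Lambda$.
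\end{proof}

\begin{stmt}{Lemma 4.4.}
We have $\Pi(T,T_0)=\pm\partial^{-1}$, and
\begin{equation*}\tag{4.4.1}
\Pi(T_0,T)=\pm\prod_{a\to b}\ \prod_{s'\in\CS_a^-,\ s\in\CS_b^+}(z_{s'}-z_s).
\end{equation*}
In type $C$, the arrows are taken up to transposition.
\end{stmt}

\begin{proof}
We write $\mathbf 1(\cdot)$ for the truth value of a statement. Let $s,s'\in\wt\CS$ have shapes $b=(i_s,j_s)$ and $a=(i,j)$. We count each pair of boxes $((s,l^\circ),(s',l))$ with the sign $+$, and each pair $((s,l),(s',l))$ with the sign $-$. Let $\chi_\infty(s,s')$ be the total. Let $\chi(s,s')$ be the total over the pairs in which the stage of the first box is at least that of the second. A direct count gives
\begin{equation*}\tag{4.4.2}
\chi_\infty(s,s')=\mathbf 1(i_s<i)+\mathbf 1(j_s<j)-1 .
\end{equation*}
We claim that
\begin{equation*}\tag{4.4.3}
\begin{split}
\chi(s,s')=-\mathbf 1(b\ge a)&+\mathbf 1(s\in\CS_a^-,\ s'\in\CS_a^+)\\
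&+\mathbf 1(a\to b,\ s\in\CS_b^+,\ s'\in\CS_a^-).
\end{split}
\end{equation*}

Let $u$ be the characteristic function of $O_s$, and let $k_0=\kappa(s',0)$. The box $(s',0)$ contributes $-u(k_0,k_0)$ to $\chi(s,s')$. A box $(s',l)$ with $0<|l|\le k_0$ contributes $0$. For $l>k_0$, a box $(s',l)$ of stage $k$ contributes $u(l-1,k)-u(l,k)$, and a box $(s',-l)$ of stage $k$ contributes $u(k,l-1)-u(k,l)$. This sum telescopes along the boundary of $O_{s'}$. If $m_1,\dots,m_h$ are the maximal cells of $O_{s'}$ in their natural order, we obtain
\[
\chi(s,s')=-\sum_ku(m_k)+\sum_ku(m_k\wedge m_{k+1}).
\]

For $s'\in\CS_a^+$, this is $-u(a)$, which agrees with (4.4.3). For $s'\in\CS_a^-$, it is
\[
E(u)=-u(i,j')-u(i-1,j-1)-u(i',j)+u(i-1,j')+u(i',j-1),
\]
also when $j'=j-1$ or $i'=i-1$. For the characteristic function $u_0$ of $[0,b]$, we have
\begin{align*}
E(u_0)+u_0(a)&=\mathbf 1(i_s=i-1,\ j'\le j_s<j-1)+\mathbf 1(j_s=j-1,\ i'\le i_s<i)\\
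&=\mathbf 1(a\to b).
\end{align*}
By (4.2.1), the value of $E$ on the characteristic function of $\Omega_b$ is also $\mathbf 1(a\to b)$. This proves (4.4.3).

Consider type $A$. The pairs counted above are those for which $\omega\neq1$, and $\omega=(z_s-z_{s'})^{\pm1}$ according to the sign. For such a pair, the relation $\le_T$ is the condition on stages in the definition of $\chi$. The relation $\le_{T_0}$ means that $\beta(b)\le\beta(a)$. Pairs inside one segment occur in neither product.

If $\beta(b)\le\beta(a)$, then $|\beta(b)|\ge|\beta(a)|$. So there is no arrow $a\to b$, and $\chi_\infty=-\mathbf 1(b\ge a)$. The pair $(s,s')$ contributes only to $\Pi(T,T_0)$, with the exponent
\[
\chi_\infty-\chi=-\mathbf 1(s\in\CS_a^-,\ s'\in\CS_a^+).
\]
If $\beta(b)>\beta(a)$, then $b\not\ge a$. The pair contributes only to $\Pi(T_0,T)$, with the exponent
\[
\chi=\mathbf 1(a\to b,\ s\in\CS_b^+,\ s'\in\CS_a^-).
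\]
This proves the lemma in type $A$.

In type $C$, take $s,s'\in\CS$. Up to sign, two boxes on the same side give a factor $(z_s-z_{s'})^{\pm1}$, and two boxes on opposite sides give $(z_s-z_{\bar s'})^{\pm1}$. If the first box has the letter $0$, we get both factors. Thus the contribution of $(s,s')$ is the product of the contributions computed above for $(s,s')$ and for $(s,\bar s')$. The same computation applies, since $\beta(\bar a)=\beta(a)$. For $s=s'$, the pairs beginning with $(s,0)$ do not occur, because this box has the largest stage. So only $(2z_s)^{\chi_\infty(s,\bar s)-\chi(s,\bar s)}=1$ remains. The lemma is proved.
\end{proof}

\section{Euler classes of signed quivers}

\para{5.1.}
A \emph{signed quiver} is a finite acyclic quiver $\Gamma$ without isolated vertices, with the following data. Each arrow $\alpha$ has a sign $\eta_\alpha=\pm1$. Each vertex $v$ has a non-empty set of variables $Z_v=Z_v^+\sqcup Z_v^-$.

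Let $\ol\CH_v$ be the ring of polynomials symmetric in $Z_v^+$ and in $Z_v^-$, modulo the symmetric polynomials in $Z_v$ of positive degree. This is the cohomology ring of a Grassmannian. Set
\[
\epsilon_\Gamma=\prod_{\alpha:v\to w}\ \prod_{z\in Z_v^-,\ z'\in Z_w^+}(z-\eta_\alpha z'),
\qquad
A(\Gamma)=\Bigl(\bigotimes_v\ol\CH_v\Bigr)\Big/\Ann\epsilon_\Gamma .
\]

\begin{stmt}{Theorem 5.2.}
Let $\Gamma$ be a signed quiver. In type $A$, assume that all the signs are $+$. One can compute in polynomial time $n$, $\Bc$ and $\Bm$ such that $L(\Bc)_{\Bm}\simeq A(\Gamma)$ as graded vector spaces, up to shift. The rank $n$ does not depend on the sets $Z_v^\pm$, and $\Bc$ is supported on the roots $\beta(i,j)$.
\end{stmt}

\begin{proof}
By Proposition 3.8 and Lemmas 4.3 and 4.4, the assertion holds for the Euler class (4.4.1) of any configuration. We reduce the general case to this one.

Let $\wt\CG$ be a subset of a grid $[1,M]^2$. We draw an arrow from each point to the preceding point of $\wt\CG$ in its row, and to the preceding point in its column. Send $(x,y)\in\wt\CG$ to $(i,j)$, where
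\begin{align*}
i&=(M+1)x+\sharp\{y'\le y\mid(x,y')\in\wt\CG\},\\
j&=(M+1)y+\sharp\{x'\le x\mid(x',y)\in\wt\CG\}.
\end{align*}
The image satisfies (4.1.1) and (4.1.2), and it has the same arrows. This construction commutes with transposition.

Call an arrow $a\to b$ a \emph{wire} if $|\CS_a^\pm|=|\CS_b^\pm|$. Its factor in (4.4.1) is, up to sign, the class $\iota_*1$ of the diagonal $\iota$ in the square of a Grassmannian. We have $f\cdot\iota_*1=\iota_*\iota^*f$, where $\iota_*$ is injective and $\iota^*$ is surjective. So the algebra $\ol\CH/\Ann\epsilon$ does not change if we delete this factor and identify the variables of $a$ with those of $b$.

Now let $[1,M]$ consist of the vertices of $\Gamma$, the arrows $\alpha$ of $\Gamma$, and a second copy $\alpha'$ of each negative arrow. We put the vertices first, in such a way that $v>w$ for every arrow $v\to w$. For each $\alpha:v\to w$, we put into $\CG$ the points
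\begin{align*}
&(v,\alpha),\ (w,\alpha)&&\text{ if }\eta_\alpha=1,\\
&(v,\alpha),\ (\alpha',\alpha),\ (w,\alpha')&&\text{ if }\eta_\alpha=-1 .
\end{align*}
The last point in each line receives sets $\CS^\pm$ of the sizes $|Z_w^\pm|$, and the other points receive sets of the sizes $|Z_v^\pm|$. Set $\wt\CG=\CG$ in type $A$, and $\wt\CG=\CG\sqcup\ol\CG$ in type $C$.

Up to transposition, the arrows of $\wt\CG$ are the following. The points with first coordinate $v$ form a chain of wires. A positive arrow gives $(v,\alpha)\to(w,\alpha)$. A negative arrow gives the wire $(\alpha',\alpha)\to(v,\alpha)$ and the arrow $(\alpha,\alpha')\to(w,\alpha')$. The variables of $(\alpha,\alpha')$ are the negatives of those of $(\alpha',\alpha)$. Hence, after contracting the wires just named, we obtain $\pm\epsilon_\Gamma$.
\end{proof}

\para{5.3.}
From now on we assume (A) or (C), and all the Grassmannians are projective spaces. We use vertices of two kinds.

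For the first kind, $Z_v^+=\{z\}$ and $|Z_v^-|=d$, and we put $x=-z$. For the second kind, $Z_v^-=\{z\}$ and $|Z_v^+|=d$, and we put $x=z$. In both cases $\ol\CH_v=\Bk[x]/(x^{d+1})$. We name the vertex by its variable $x$, and we call $d$ its capacity.

We write $X^i$ for the basis element $x^{d-i}$, and we use capital letters in the same way for the other variables. Thus $xX^i=X^{i-1}$ for $i>0$, and $xX^0=0$. In this notation, $\epsilon_\Gamma$ is a polynomial in the capital letters, which we call the \emph{state} of $\Gamma$. If the state is $\pm F$, then $A(\Gamma)\simeq A_F$, since the variables which do not occur in $F$ kill it.

\para{5.4.}
A \emph{pair} consists of two vertices $x,\bar x$ of the first kind, with capacities $d$ and $d+2$, and of two arrows $x\to\bar x$. An arrow with sign $\eta$ contributes $\pm h_d(x,\eta\bar x)$, where $h_d$ is the complete symmetric polynomial.

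In case (A), take $d=p$ and two positive arrows. Over $\ZZ$, the state is
\[
h_d(x,\bar x)^2\,X^d\bar X^{d+2}=(d+1)\bar X^2+d\,X\bar X+(d-1)X^2 .
\]
In case (C), take $d=2$ and two arrows of opposite signs. The state is
\[
(x^4+x^2\bar x^2+\bar x^4)\,X^2\bar X^4=\bar X^2+X^2 .
\]
So the middle term vanishes in both cases, and the state of a pair is
\begin{equation*}\tag{5.4.1}
\bar X^2+\xi X^2,\qquad \xi=-1\text{ in (A)},\quad \xi=1\text{ in (C)}.
\end{equation*}
This cancellation is the source of the difference from symmetric types in characteristic zero.

\para{5.5.}
Let $Z$ be a non-empty set of vertices of the first kind, and let $0\le r\le|Z|$. The \emph{test} $(Z,r)$ is the following operation. We add a vertex $u$ of the second kind, with capacity $|Z|-r$, and a positive arrow from $u$ to each $x\in Z$. The new factor is $\prod_{x\in Z}(u+x)$. Hence a state $\Phi$ is changed into
\begin{equation*}\tag{5.5.1}
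\sum_{i\ge r}U^{i-r}e_i(Z)\,\Phi,
\end{equation*}
where $e_i$ is the elementary symmetric polynomial. A monomial which contains fewer than $r$ of the letters of $Z$ is killed. If it contains exactly $r$ of them, then each of these $r$ exponents is lowered by one, and $U$ does not appear.

\begin{stmt}{Lemma 5.6.}
Let $D\ge2$ and $c=\pm1$. By applying tests to at most $D+1$ pairs, one obtains the state
\[
\bar X_1\cdots\bar X_D+c\,X_1\cdots X_D .
\]
In case {\rm(C)}, we allow one arrow of a test to be negative.
\end{stmt}

\begin{proof}
Take pairs $(x_j,\bar x_j)$ for $j\in\ZZ/D\ZZ$, and apply all the tests $(\{x_j,\bar x_{j+1}\},1)$. In a term of the expansion, each test selects at least one of its two variables. By (5.4.1), the product $x_j\bar x_j$ kills the state. So in a non-zero term exactly one variable is selected from each test, and exactly one from each pair. Thus either all the $x_j$ or all the $\bar x_j$ are selected. We obtain the required state with $c=\xi^D$.

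To obtain $c=-\xi^D$, do the same with $D+1$ pairs. Then apply the test $(\{x_{D+1},\bar x_{D+1}\},1)$, giving the sign $-\xi$ to the arrow to $x_{D+1}$. In case (A) this sign is $+$.
\end{proof}

\para{5.7.}
We prove Theorem 2.6. Write $F=\sum_kc_kY_{J_k}$ with $c_k=\pm1$. For each $k$, take the quiver of Lemma 5.6, with variables $x_{kj},\bar x_{kj}$ for $j\in J_k$. For each $j\in[1,m]$, take a pair $(s_j,y_j)$. The state of the disjoint union is, up to sign,
\begin{equation*}\tag{5.7.1}
\prod_{k=1}^K\Bigl(\prod_{j\in J_k}\bar X_{kj}+c_k\prod_{j\in J_k}X_{kj}\Bigr)
\prod_{j=1}^m\bigl(Y_j^2+\xi S_j^2\bigr).
\end{equation*}
We apply the following tests.
\begin{enumerate}
\item[(i)] The set of all the $\bar x_{kj}$, with $r=(K-1)D$.
\item[(ii)] The set of all the $y_j$, with $r=D$.
\item[(iii)] For each $j$, the set $\{s_j\}\cup\{x_{kj}\mid J_k\ni j\}$, with $r=1$.
\item[(iv)] The set of all the $s_j$, with $r=m-D$.
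\end{enumerate}

A term of (5.7.1) is given by the set $\mathcal K$ of those $k$ for which $\prod X_{kj}$ is chosen, and the set $J$ of those $j$ for which $Y_j^2$ is chosen. It survives (i), (ii) and (iii) only if
\[
|\mathcal K|\le1,\qquad |J|\ge D,\qquad J\subset\bigcup_{k\in\mathcal K}J_k .
\]
Hence $\mathcal K=\{k\}$ and $J=J_k$ for some $k$.

For this term, every test finds exactly $r$ letters. Test (i) removes the letters $\bar X$. Test (ii) leaves $Y_{J_k}$. The tests (iii) remove the letters $X$, and lower $S_j^2$ to $S_j$ for $j\notin J_k$. Test (iv) removes these $S_j$. So the final state is $\pm F$.

The quiver is acyclic and has polynomial size. In case (A) all of its arrows are positive, and only the capacities depend on $p$. Theorem 2.6 now follows from Theorem 5.2. \qed

\section{Complexity of simple characters}

\para{6.1.}
Let $B=\Bk[y_1,\dots,y_m]/(y_1^2,\dots,y_m^2)$. Let $M=(M_{\rho\sigma})$ be a matrix whose entries are $0$ or $\pm y_j$, and in which every $y_j$ occurs. Since $B$ is a commutative Frobenius algebra, the $B$-modules spanned by the rows and by the columns of $M$ have the same dimension over $\Bk$. We denote it by $\operatorname{rk}M$. With new variables $V_\rho$ and $W_\sigma$, define a multilinear form of degree $m+1$ by
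\[
F_M=\sum_{\rho,\sigma}V_\rho W_\sigma\,(M_{\rho\sigma}\,Y_1\cdots Y_m).
\]

The span of its derivatives is graded by the degrees in $V$ and in $W$. The parts of bidegree $(0,1)$ and $(1,0)$ are the row module and the column module of $M$. The part of bidegree $(0,0)$ is the maximal ideal of $B$. The part of bidegree $(1,1)$ is the quotient of $B$ by its socle. Therefore
\begin{equation*}\tag{6.1.1}
\dim A_{F_M}=2\operatorname{rk}M+2(2^m-1).
\end{equation*}

\begin{stmt}{Proposition 6.2.}
Let $\mathcal L$ be a language in $\PS$. From a string $w$, one can compute in polynomial time four forms $F_1,\dots,F_4$ as in Theorem 2.6 such that, over every field,
\[
\dim A_{F_2}+\dim A_{F_3}-\dim A_{F_1}-\dim A_{F_4}=
\begin{cases}2&\text{ if }w\in\mathcal L,\\ 0&\text{ otherwise.}\end{cases}
\]
\end{stmt}

\begin{proof}
We use the idea of symmetric computation from \cite{LP}. Consider a program with finitely many instructions, acting on a memory of binary cells. Two of the instructions are halting: one accepts, and the other rejects. Every other instruction $\rho$ reads a prescribed cell $i(\rho)$, flips it, and passes to an instruction which depends on the value read.

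A Turing machine for $\mathcal L$ with the input $w$ is converted in polynomial time into such a program. We keep the state and the head position in the name of the instruction, and we read or overwrite a cell by one or two flips. We let the program begin, at an instruction $\rho_0$, by checking that all the cells are $0$. If they are not, it rejects. If they are, it writes $w$ and runs the machine. By recording the parity of time, we ensure that no instruction passes to itself. Let $\rho_1$ be the accepting instruction.

Take variables $y_{i,0},y_{i,1}$ for each cell $i$, and one more variable $y_*$. The matrix $M_1$ has a row for each instruction. If $\rho$ passes to $\rho'$ on reading the value $v$ in the cell $i=i(\rho)$, we add a column with the entry $y_{i,1-v}$ in the row $\rho$ and the entry $-y_{i,v}$ in the row $\rho'$. We also add a diagonal block $(y_*)$ of size one, so that every variable occurs.

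Let $M_2$ be obtained from $M_1$ by adding a column whose only non-zero entry is $y_*$, in the row $\rho_0$. Define $M_3$ in the same way with $\rho_1$. Let $M_4$ have both new columns. Put $F_k=F_{M_k}$.

We compute the left kernel of $M_1$, ignoring the diagonal block. Write a row vector as $b_\rho=\sum_E\phi(\rho,E)\,y^E$, where $E$ runs over the sets of variables. The column above imposes $y_{i,1-v}b_\rho=y_{i,v}b_{\rho'}$. This amounts to the following conditions.
\begin{enumerate}
\item[(a)] If $E$ contains $y_{i,v}$ but not $y_{i,1-v}$, then $\phi(\rho,E)=\phi(\rho',E')$, where $E'$ is obtained by exchanging these two variables.
\item[(b)] If $E$ contains neither of them, then $\phi(\rho,E)=\phi(\rho',E)=0$.
\end{enumerate}
Draw an edge $(\rho,E)\to(\rho',E')$ in the situation (a), and mark the two vertices in the situation (b). The dimension of the kernel is the number of connected components without marked vertices.

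For $k=0,1$, let $\Sigma_k$ be the set of vertices $(\rho_k,E)$ with $y_*\notin E$. The two new columns mark $\Sigma_0$ and $\Sigma_1$, respectively. Hence
\[
\operatorname{rk}M_2+\operatorname{rk}M_3-\operatorname{rk}M_1-\operatorname{rk}M_4
\]
is the number of unmarked components for $M_1$ which meet both $\Sigma_0$ and $\Sigma_1$.

Each vertex has at most one outgoing edge, and the vertices of $\Sigma_1$ have none. So a vertex $(\rho_0,E)\in\Sigma_0$ is connected to $\Sigma_1$ if and only if the directed path from it ends in $\Sigma_1$. Because of the initial check, this happens if and only if $E$ is the set of all the $y_{i,0}$ and $w\in\mathcal L$. In the component of this vertex, every set contains exactly one variable of each cell, and so no vertex is marked. The proposition follows from (6.1.1).
\end{proof}

\para{Remark 6.3.}
It was shown in \cite{GKPT} that computing the dimension of the space of partial derivatives of a sparse polynomial is $\#\mathsf P$-hard, and it was asked whether this function belongs to $\#\mathsf P$. By Proposition 6.2 it does not, unless $\PP=\PS$.

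\para{6.4.}
We prove Theorem 2.7. By Theorem 2.6 and Proposition 6.2, membership in $\mathcal L$ is decided by the positivity of an alternating sum of four numbers $\dim L(\Bc)_{\Bm}$. This proves the hardness in (i). Call $\Bc$ \emph{special} if it is supported on the roots $\beta(i,j)$. We also see that

\medskip\noindent
(6.4.1) \ if $\dim L(\Bc)_{\Bm}$ belongs to $\GapP$ for special $\Bc$, then $\PP=\PS$.

\medskip
Suppose that the entries of $P^{\Bk}$ belong to $\GapP$. By (2.3.1), if $\Bc'$ is special, then so is the label of every composition factor of $\ol\Delta(\Bc')$. By (2.3.2), the submatrices of $P^{\Bk}$ on the special labels of a given weight form a triangular family. Their inverses belong to $\GapP$ by Proposition 1.3. By Lemma 3.4 (ii), $\dim\ol\Delta(\Bc')_{\Bm}$ belongs to $\#\mathsf P$ for special $\Bc'$. Thus (1.1.1) and (6.4.1) give (ii).

It remains to compute $\dim L_{\Bm}$ in polynomial space. Let $r$ be the height of the weight of $L$. By (2.4.1), we can find $i$ with $a=\varepsilon_i(L)>0$, and the label of $L'=\tilde e_i^{\,a}L$. Let $e$ be the sum of the $e(\nu)$ over the words ending with $i^a$. By \cite[Section 3.2]{KL1}, $L$ is the quotient of $M=L'\circ S_{\alpha_i}^{\circ a}$ by the submodule
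\[
\{v\in M\mid e\tau_wv=0\text{ for all }w\in\mathfrak S_r\}.
\]

All these modules have dimension at most $r!$. To pass from $L'$ to $M$, we expand the product of a generator and a $\tau_w$ in the standard basis of $R$. This is a linear system in $\SP$, in polynomially bounded degree. So the matrices of $L$ are obtained from those of $L'$ by iterated products and linear systems of exponential size. Over a prime field, such problems can be solved in space polylogarithmic in their size (\cite{BGH}, \cite{Mu}). There are at most $r$ steps, so all the bit lengths remain at most exponential. If we recompute each entry whenever it is needed, the total space is polynomial.

The last assertion of the theorem follows from (ii) and Proposition 1.3. \qed

\section{Symmetric groups}

\para{7.1.}
Let $S^\lambda$ be the Specht module of a symmetric group over $\mathbb F_p$, and let $D^\mu$ be the simple module attached to a $p$-regular partition $\mu$. Let $E_i$ be the functor of $i$-restriction, for $i\in\ZZ/p\ZZ$. The numbers $\dim E_{i_1}\cdots E_{i_r}D^\mu$, for $r\le|\mu|$, include the coefficients of the formal character of $D^\mu$ and their partial sums. By computing the formal character, we mean computing these numbers.

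By \cite{BK}, the blocks of symmetric groups are quotients of KLR algebras of type $A_{p-1}^{(1)}$, and $E_i$ removes a last letter $i$. The operator $\tilde f_i$ of 2.4 adds the good node of residue $i$, whenever there is one (\cite{K}, \cite{LV}).

\begin{stmt}{Theorem 7.2.}
{\rm(i)} The function $(p,\mu,i_1,\dots,i_r)\mapsto\dim E_{i_1}\cdots E_{i_r}D^\mu$ is $\PS$-hard.

{\rm(ii)} If the function $(p,\lambda,\mu)\mapsto[S^\lambda:D^\mu]$ belongs to $\GapP$, then $\PP=\PS$.
\end{stmt}

\begin{proof}
Let $F$ be one of the four forms of Proposition 6.2. The rank $n$ in Theorem 2.6 does not depend on $p$. So we can choose one prime $p$, of polynomial size, with $p>2n+1$ for all four forms. Let $L=L(\Bc)$ and $\Bm$ correspond to $F$ over $\mathbb F_p$. We identify $I$ with the subdiagram $\{1,\dots,2n+1\}$ of $\ZZ/p\ZZ$. Since this is a tree, the signs in the $Q_{ij}$ are immaterial. Write $L=\tilde f_{j_r}\cdots\tilde f_{j_1}\mathbf 1$ as in (2.4.1).

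Let $\pi$ be the $p$-core whose abacus has $2r(p-1-j)$ beads on the runner $j$, for $0\le j<p$. It has polynomial size. For each $j\ne0$, it has $2r$ addable $j$-nodes and no removable $j$-node. Adding a node lowers each coordinate of the weight by at most $2$. Hence we can add good nodes of residues $j_1,\dots,j_r$ to $\pi$, one after another. Let $\mu$ be the resulting partition. We claim that
\begin{equation*}\tag{7.2.1}
\operatorname{Res}D^\mu\simeq D^\pi\boxtimes L,
\end{equation*}
where $\operatorname{Res}$ is the restriction whose first factor has the weight of $D^\pi$.

Let $L'$ be any simple module with letters in $I$. No word of $D^\pi$ ends with a letter of $I$. So the Mackey filtration gives $\operatorname{Res}(D^\pi\circ L')=D^\pi\boxtimes L'$. Thus $D^\pi\circ L'$ has a simple head $D(L')$, with the same restriction.

For $j\in I$, the module $\tilde f_jD(L')$ is a simple quotient of $D^\pi\circ L'\circ S_{\alpha_j}$. Its restriction is a non-zero quotient of $D^\pi\boxtimes(L'\circ S_{\alpha_j})$. By adjunction, $\tilde f_jD(L')=D(L'')$ for some simple $L''$, and then $L''$ is a quotient of $L'\circ S_{\alpha_j}$. Hence $\tilde f_jD(L')=D(\tilde f_jL')$, and (7.2.1) follows by induction.

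Write $\nu(\Bm)=i_1\cdots i_r$. By (7.2.1),
\begin{equation*}\tag{7.2.2}
E_{i_1}\cdots E_{i_r}D^\mu\simeq D^\pi\otimes e(\nu(\Bm))L .
\end{equation*}
As $D^\pi=S^\pi$, its dimension is given by the hook formula. So (i) follows from (2.2.2), Theorem 2.6 and Proposition 6.2.

Let $(a_{\mu\lambda})$ be the inverse of the decomposition matrix, restricted to $p$-regular partitions. This matrix is unitriangular for the dominance order, along which $\sum_i\lambda_i^2$ strictly increases. Under the hypothesis of (ii), $a_{\mu\lambda}$ therefore belongs to $\GapP$ by Proposition 1.3.

Let $t_\lambda$ be the number of chains of partitions from $\pi$ to $\lambda$ in which the $k$-th step adds the number of nodes, and the residue, prescribed by the $k$-th block of $\Bm$. This is a $\#\mathsf P$ function. The core $\pi$ is alone in its block. So the branching rule for Specht modules, together with (7.2.2) and (2.2.2), gives
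\[
\dim A_F=\dim L_{\Bm}=\sum_\lambda a_{\mu\lambda}t_\lambda .
\]
This belongs to $\GapP$, and (ii) follows from Proposition 6.2.
\end{proof}

\section{Examples}

\para{8.1.}
In type $A$, take $\CC=\{(5,5),(4,2),(2,4),(1,1)\}$, with $|\CS_a^+|=1$ and $|\CS_a^-|=d$ for every $a$. The four arrows form a square of wires. After contracting three of them, $\epsilon$ becomes the Euler class of $\mathbb P^d$, up to sign. Hence $\dim L(\Bc)_{\Bm}$ is $1$ if $d+1\ne0$ in $\Bk$, and $0$ otherwise. For $d=1$ this is $2$-torsion of the kind found in \cite{W1} for the Kashiwara--Saito singularity.

\para{8.2.}
In type $C$ over $\mathbb Q$, take $\CC=\{(8,5),(7,2),(4,1)\}$, with the same sizes. Up to transposition, the arrows are
\[
(8,5)\to(7,2),\qquad(7,2)\to(4,1),\qquad(8,5)\to(1,4).
\]
After contracting the first two, $\epsilon$ becomes $\pm h_d(x,-x)$ in $\mathbb Q[x]/(x^{d+1})$. Hence $\dim L(\Bc)_{\Bm}$ is $1$ for even $d$, and $0$ for odd $d$. The folding has produced a cancellation in characteristic zero.

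\para{8.3.}
Let $F=\sum_JV_JY_J$, where $J$ runs over the subsets of $[1,8]$ with three elements, and the $V_J$ are new variables. Its $56+8$ first derivatives are independent. Its non-zero second derivatives are the $28$ monomials $Y_aY_b$ and the $28$ forms $\sum_cV_{\{a,b,c\}}Y_c$. By Theorem 2.6, in each of the cases (A) and (C) there is a monomial in which an element of $\mathbf B^{\Bk}$ has, up to a power of $q$, the coefficient
\[
q^{-4}+64q^{-2}+56+64q^2+q^4 .
\]
This is not unimodal. For the canonical basis in type $A$, such a coefficient is excluded by the relative hard Lefschetz theorem.

\end{document}
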